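\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\hor}{\operatorname{hor}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Eu}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
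\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fD}{\mathfrak{D}}

\begin{document}

\title{Poisson Linearization over a Symplectic Leaf\\ without Compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find a necessary and sufficient condition for a smooth Poisson structure to be linearizable around an embedded symplectic leaf whose transverse Lie algebra is semisimple, of any real type. The structure must have a complete system of Casimir functions, and one cohomology class must vanish. This class is detected by the symplectic areas of cycles in nearby leaves. For Lie algebras of compact type the criterion reduces to Vorobjev's semilocal linearization theorem. The leaf need not be compact, and reductive Lie algebras with finite holonomy on the center are allowed. As an application, a smooth Poisson structure with linear part $\mathfrak{sl}_{2m+1}(\R)$ is linearizable if and only if its rank does not exceed the maximal rank of the linear part.
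\end{abstract}

\section{Introduction}

The subject of this paper is the smooth linearization of a Poisson structure around a symplectic leaf whose transverse Lie algebra is semisimple but need not be compact.

Consider an embedded symplectic leaf $(B,\omega)$ of a Poisson manifold $(M,\Psi)$, with normal bundle $\pi:E\to B$ and transverse Lie algebra $\fg$. An exponential map (a tubular neighborhood) $\mathbf f:E\to M$ gives a Poisson tensor $\Pi=\mathbf f^*\Psi$. The first jet of $\Pi$ along $B$ determines the \textit{linearized Poisson structure} $\Pi^{(1)}$ of Vorobjev \cite{Vo1}. One calls $\Psi$ \textit{linearizable} at $B$ if the germs of $\Pi$ and $\Pi^{(1)}$ are isomorphic by a diffeomorphism fixing $B$ pointwise.

Suppose first that $B$ is a point and $\fg$ is semisimple. Linearization is then always possible in the formal \cite{We1} and analytic \cite{Co1} categories. In the smooth category it is possible for compact $\fg$ \cite{Co2} and for $\mathfrak{sl}_2(\mathbb C)$ \cite{MZ}. It can fail for $\mathfrak{sl}_2(\R)$ \cite{We1}, and for every $\fg$ of real rank at least two, where a flat perturbation can raise the rank of the tensor \cite{We2}.

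For $\dim B>0$ it can fail even when $\fg$ is compact \cite{DW}. Vorobjev \cite{Vo2} identified the obstruction. He proved that for $\fg$ semisimple \textit{of compact type}, $\Pi$ is isomorphic to a deformation $\Pi^{(1)}_C$ of $\Pi^{(1)}$ by a Casimir-valued $2$-cocycle $C$ on $B$ (see also \cite{Br}), and that $\Psi$ is linearizable exactly when the class of $C$ vanishes. Later, Crainic and M\u arcu\c t \cite{CM,Ma2} proved linearizability when the Lie algebroid of the leaf comes from a compact principal bundle with trivial second cohomology. In all these semilocal theorems $\fg$ is a compact Lie algebra. For other $\fg$ there are formal results, both for Poisson structures \cite{Ma1} and for singular foliations \cite{Ce,LR}.

Here we extend the two theorems of \cite{Vo2} to all semisimple Lie algebras. In fact we only assume:
\begin{itemize}
\item[(H)] \textit{$\fg$ is reductive, and the linear holonomy of $B$ acts on the center of $\fg$ through a finite group.}
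\end{itemize}
Let $r$ be the rank of $\fg$. A \textit{complete system of Casimir functions} consists of Casimir functions $c_1,\dots,c_r$ near $B$ such that $dc_1\wedge\dots\wedge dc_r$ does not vanish to infinite order at any point of $B$. The model $\Pi^{(1)}$ has such a system, so its existence is necessary for linearizability.

In place of Casimir-valued forms on $B$ we use closed $2$-forms $C$ along the leaves of $\Pi^{(1)}$ which vanish to second order on $B$. Adding $C$ to the symplectic forms of the leaves gives a smooth Poisson tensor $\Pi^{(1)}_C$. Let $P\to B$ be the principal bundle of the linear Poisson holonomy.

\begin{claim}[Normal Form Theorem]
The germ of $\Psi$ at $B$ is isomorphic to some $\Pi^{(1)}_C$ if and only if $\Psi$ has a complete system of Casimir functions. If $\pi_1(P)$ is finite, this holds if and only if $\rank\Psi\le\dim M-r$ near~$B$.
\end{claim}

The form $C$ has a class $[C]$ in a vector space $\mathcal H$ built from the first jet of $\Psi$; see (\ref{eq:H}).

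\begin{claim}[Semilocal Linearization Theorem]
The following are equivalent.
\begin{itemize}
\item[\rm(i)] $\Psi$ is linearizable at $B$.
\item[\rm(ii)] $\Psi$ has a complete system of Casimir functions and $[C]=0$.
\item[\rm(iii)] For some exponential map, $\Pi$ and $\Pi^{(1)}$ have the same leaves near $B$, and every $2$-cycle in such a leaf has the same symplectic area for both.
\end{itemize}
\end{claim}

For compact semisimple $\fg$ the Casimir functions always exist, by Conn's theorem and \cite{Vo2}, and (ii) becomes Vorobjev's condition. For noncompact $\fg$ his condition cannot be kept as it stands: in Example~\ref{ex:sl2} a linearizable structure has a Casimir cocycle which is nontrivial in the sense of \cite{Vo2}. The criterion also has consequences at a single point.

\begin{claim}
Let $n\ge3$ be odd. A smooth Poisson structure with linear part $\mathfrak{sl}_n(\R)$ at a zero is linearizable there if and only if its rank is at most $n^2-n$ nearby.
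\end{claim}

We do not use the Nash--Moser method. After a formal normalization we blow up the singular set. The closed leaves in the exceptional divisor have transverse Lie algebras with smaller semisimple part, so they can be treated by induction. This solves the problem on a cone around the normal elements of $\fg$, and a gradient flow spreads the solution to a full neighborhood.

Several ingredients are borrowed. The separation of formal and flat parts, with a retraction onto normal matrices, is due to M\u arcu\c t and Zeiser for $\mathfrak{sl}_2(\mathbb C)$ \cite{MZ}. The flow is that of Ness \cite{Ne}, and the estimates along it are of Sternberg's type \cite{St}. We also use Euler-like vector fields \cite{BLM} and the homotopy argument of \cite{Vo1,Vo2}.

The plan is the following. Section~2 collects properties of the foliation by adjoint orbits. Section~3 contains a linearization theorem for singular foliations (Theorem~\ref{th:local}). In Section~4 we show that a cocycle on the linear model is exact if it is formally exact along all closed leaves (Theorem~\ref{th:exact}). The main results are Theorems~\ref{th:normal} and~\ref{th:main} in Section~5, which ends with applications and examples.

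\section{Adjoint foliations}

\subsection{Preliminaries}

All objects are of class $C^\infty$. \textit{Flat} means vanishing with all derivatives. A \textit{singular foliation} $\F$ is a locally finitely generated involutive sheaf of modules of vector fields \cite{AS}, and $T\F$ is its tangent distribution. A vector field $v$ is \textit{foliate} if $[v,\F]\subset\F$. Its flow then preserves $\F$, since the pull-backs of generators satisfy a linear differential equation.

Let $\fl=\fs\oplus\fz$ be a real reductive Lie algebra with center $\fz$, rank $r$, and a nondegenerate invariant form $\langle\,,\rangle$. The fields $\xi_a(x)=[a,x]$, $a\in\fs$, generate a singular foliation $\F_\fl$. Let $\chi=(\chi_1,\dots,\chi_r)$ be homogeneous generators of the invariant polynomials of $\fs$, together with linear coordinates on $\fz$. \textit{Regular} will mean regular semisimple. For regular $x$, the gradients $\nabla\chi_i(x)$ form a basis of the centralizer $\fl_x$, and $\fl=\fl_x\oplus[\fs,x]$ is an orthogonal sum.

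Fix a Cartan decomposition $\fs=\mathfrak k\oplus\fp$ and a Euclidean product $(\,,)$ on $\fl$ for which $\fs\perp\fz$, $\ad\mathfrak k$ is skew and $\ad\fp$ is symmetric. Define $\mu:\fl\to\fp$ by $(\mu(x),a)=([a,x],x)$. We shall use the following known facts.
\begin{itemize}
\item[(F1)] (Chevalley, Kostant \cite{Ko}.) The equivariant polynomial maps $\fl\to\fl$ are generated over $\R[\chi]$ by the $\nabla\chi_i$. If $u$ is semisimple, then $\fl_u$ is reductive of rank $r$ and acts semisimply on $\fl$, and $u+\fl_u$ is a slice to the orbit of $u$. On this slice $\chi(u+y)=\Theta(\chi'(y))$, where $\chi'$ are the generators for $\fl_u$ and the polynomial map $\Theta$ is a local diffeomorphism at $0$.
\item[(F2)] (Dixmier \cite{Di}.) A polynomial vector field annihilating $\chi$ is a polynomial combination of the $\xi_a$.
\item[(F3)] (See \cite{RS} and \cite[Theorem~1.1]{BL}.) The closed orbits of $\Int\fl$ are the semisimple ones, and each fiber of $\chi$ contains finitely many of them. The zeros of $\mu$ are semisimple. For every $y$ there is $a\in\fp$ such that $e^{t\ad a}y$ tends to a semisimple element as $t\to\infty$.
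\item[(F4)] (Malgrange \cite[Ch.~VI]{Mg}.) Let $A$ be a real analytic matrix and $f$ a smooth vector function on an open set. If $Ag=f$ has a formal solution at every point, then it has a smooth solution.
\item[(F5)] (\cite{BLM}.) Let $\Eu$ be the Euler field of a vector bundle and $m_t$ the dilations. If $X-\Eu$ vanishes to second order on the zero section, then the time-one map $\phi$ of $t^{-1}m_t^*(X-\Eu)$ satisfies $\phi^*X=\Eu$ near that section.
\end{itemize}
In (F5), $\phi$ agrees with the identity to first order. If $X-\Eu$ is flat on the zero section, so is $\phi-\id$. If $X=\Eu$ on a cone, then $\phi=\id$ on that cone.

\textbf{The linear model.} Call a subgroup $G\subset\Aut\fl$ \textit{admissible} if it contains $\Int\fl$ with finite index. For a principal $G$-bundle $P\to B$, the bundle $E=P\times_G\fl$ carries a singular foliation $\F_E$. In a trivialization with base coordinates $y$, it is generated by the $\partial/\partial y_i$ and the $\xi_a$. Let $I$ be the ideal of the zero section $B$, and let $O_2$ denote terms vanishing to second order on $B$. Writing a field as $\sum f_i\,\partial/\partial y_i+\xi_{a(y,x)}$, we see that
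\begin{equation}\label{eq:IF}
v\in\F_E,\quad v|_B=0,\quad\text{vertical part of $v$}=O_2\quad\Longrightarrow\quad v\in I\F_E.
\end{equation}
Let $\fD$ be the group of germs of diffeomorphisms which fix $B$ pointwise and induce the identity on its normal bundle.

\subsection{Infinitesimal automorphisms}

A vector field on an open subset of $\fl$ is \textit{equivariant} if it commutes with all $\xi_a$. Its value at a regular point $x$ then lies in $\fl_x$. On $E$ we use the same word for vertical fields which, in trivializations, are equivariant and independent of $y$. We also view such fields as maps $E\to E$. Part (b) of the next lemma is close to results of \cite{BK}.

\begin{lemma}\label{le:split}
{\rm(a)} A smooth vector field on an open subset of $\fl$ which annihilates $\chi$ belongs to $\F_\fl$. Hence $v$ is foliate if and only if all $v\chi_i$ are first integrals.

{\rm(b)} Let $U$ be the product of a ball about $0$ in $\fs$ and an open subset of $\fz$. Every foliate field $v$ on $U$ is uniquely the sum of an equivariant field $v^e$ and a section of $\F_\fl$. Moreover, $v^e=\sum g_i\nabla\chi_i$, where the $g_i$ are first integrals.
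\end{lemma}

Smooth parameters are allowed, since they can be adjoined to $\fz$.

\begin{proof}
(a) By (F2) and the flatness of completions, the assertion holds for Taylor series at every point. Apply (F4).

(b) Uniqueness is clear at regular points. Put $f=v\chi$ and $A=(\langle\nabla\chi_i,\nabla\chi_j\rangle)$. It suffices to solve $Ag=f$. Indeed, $A$ is invariant and generically invertible, so $g$ will be a first integral, and (a) applies to $v-\sum g_i\nabla\chi_i$. By (F4) and Krull's intersection theorem, we need only solve the equation to each finite order at each point.

Let $u\in U$ be semisimple. Project the Taylor series of $v$ at $u$ onto the $\fl_u$-invariants. This does not change the series of $v\chi$. On $u+\fl_u$ the projected series takes values in $\fl_u$, by invariance under $\ad u$, and it is equivariant. By (F1) it is a combination of the $\nabla\chi_i$ whose coefficients are series in $\chi-\chi(u)$. Thus for each $n$ there is a polynomial $g^{(n)}$ in $\chi$ such that $R_n=f-Ag^{(n)}$ vanishes to order $n$ at $u$ on the slice. Being a first integral, $R_n$ vanishes to order $n$ at $u$ in $\fl$.

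For arbitrary $y\in U$, take $y_t=e^{t\ad a}y\to u$ as in (F3). Since $\ad a$ is symmetric, $y_t$ and $u$ lie in $U$ and the convergence is exponential. We have $R_n=R_n\circ e^{t\ad a}$ near $y$. Therefore
$$
|D^kR_n(y)|\le e^{ckt}|D^kR_n(y_t)|=O\big(e^{ckt-\varepsilon(n-k)t}\big)
$$
for some $c,\varepsilon>0$. So $D^kR_n(y)=0$ when $n$ is large compared with $k$.
\end{proof}

\begin{lemma}\label{le:factor}
If $\phi\in\fD$ preserves $\F_E$, then $\phi=\psi\circ\tau$, where $\psi=\id+O_2$ is equivariant and $\tau$ is the time-one map of a time-dependent field in $I\F_E$.
\end{lemma}

\begin{proof}
The family $\phi_t=m_t^{-1}\phi\,m_t$ is smooth, lies in $\fD$, preserves $\F_E$, and starts at the identity. Its generator $v_t$ is foliate, vanishes on $B$, and has vertical part $O_2$. In a trivialization, $v_t\chi$ does not depend on $y$. So Lemma~\ref{le:split} gives an equivariant $v_t^e$ with $v_t-v_t^e\in\F_E$, and by uniqueness it is defined along all of $B$. The Taylor terms of $v^e_t$ of degree at most one are equivariant and tangent to the orbits, so they vanish. Let $\psi_t$ be the flow of $v_t^e$. Then $\psi_t^{-1}\phi_t$ is generated by $\psi_t^*(v_t-v_t^e)$, which lies in $I\F_E$ by (\ref{eq:IF}).
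\end{proof}

A system $c=(c_1,\dots,c_r)$ of first integrals is \textit{complete} at a point if $dc_1\wedge\dots\wedge dc_r$ is not flat there. Note that a function or form which is not flat at a point is nonzero on a dense subset of a neighborhood.

\begin{lemma}\label{le:hol}
Let $h$ be a germ of diffeomorphism of $(\fl,0)$ preserving $\F_\fl$, with $d_0h\in\Int\fl$. If $c\circ h=c$ for a complete system $c$, then $h$ preserves every germ of first integral.
\end{lemma}

\begin{proof}
Elements of $\Int\fl$ and the maps $\tau$ of Lemma~\ref{le:factor} preserve all such germs. We may therefore assume that $h=\id+O_2$ is equivariant, so $h-\id=\sum g_j\nabla\chi_j$. Put $J=(dc_i(\nabla\chi_j))$. With $A$ as above,
$$
\det A\;dc_1\wedge\dots\wedge dc_r=\det J\;d\chi_1\wedge\dots\wedge d\chi_r,
$$
so $\det J$ is not flat. The formal vector field $\log h^*$ is equivariant and annihilates $c$. By (F1) it is a combination of the $\nabla\chi_j$, hence it is zero. Thus $h-\id$ is flat. Now $0=c\circ h-c=J'g$, where
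$$
J'_{ij}(x)=\int_0^1d_{x+t(h(x)-x)}c_i\,(\nabla\chi_j(x))\,dt .
$$
The matrices $J'$ and $J$ have the same Taylor series. So $\det J'\ne0$ on a dense set near $0$, and $g=0$.
\end{proof}

\subsection{Flat germs}\label{se:flat}

Write $\fl=\fm\oplus\R^q$, where either $\fm=\fs$ and $\R^q=\fz$, or $\fm=\fl$ and $q=0$. Parameters may again be adjoined to $\R^q$. Denote points by $(x,z)$ and put $\Sigma=\{x=0\}$.

\textbf{The blow-up.} Let $\nu=(\sum\chi_i^{2D/d_i})^{1/2D}$, where the sum runs over the generators for $\fm$, $d_i=\deg\chi_i$ and $D=\prod d_i$. This function is invariant and homogeneous of degree one. It vanishes exactly on the nilpotent elements of $\fs$. Put $\mathbb S=\{\nu=1\}\subset\fm$ and
$$
\hat\fl=\mathbb S\times\R\times\R^q,\qquad\beta:\hat\fl\to\fl,\quad\beta(u,\rho,z)=(\rho u,z).
$$
The adjoint action lifts to $\hat\fl$. The map
\begin{equation}\label{eq:shift}
(u,\rho,z)\mapsto((1+\rho)u,z)
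\end{equation}
embeds a neighborhood of $H=\{\rho=0\}$ equivariantly as an open subset of $\fl$. By $\chi$ on $H$ we mean its pull-back under (\ref{eq:shift}). Define
$$
Z=\{(u,0,0):\mu(u)=0\}\subset H,\qquad V_\delta=\{(x,z):|\mu(x)|<\delta|x|^2\}.
$$
By (F3), $Z$ is compact, and each set $Z_c=Z\cap\chi^{-1}(c)$ lies in finitely many closed orbits. For small $\delta$ the functions $\nu$ and $|x|$ are comparable on the cone $V_\delta$.

Functions and vector fields flat along $\Sigma$ lift to ones flat along $H$. Conversely, an object defined near $Z$ and flat along $H$ descends from $\{\rho>0\}$ to a cone $V_\delta$ near $0$, with all derivatives $O(|x|^\infty)$. To \textit{cut off} such an object means to multiply it by a function of $x/|x|$ which is supported in the cone and equals $1$ on a smaller cone. The result is smooth near $0$ and flat along $\Sigma$.

\textbf{The gradient flow.} Off $\Sigma$ put $s=-\mu(x)/|x|^2$ and $W^0=\xi_s$. This field commutes with the dilations of $x$ and preserves $\chi$. Since $d|\mu|^2=4([\mu,x],\cdot)$, we have
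\begin{equation}\label{eq:ness}
W^0|x|^2=-\frac{2|\mu|^2}{|x|^2},\qquad
W^0\frac{|\mu|^2}{|x|^4}=\frac{4\big(|\mu|^4-|[\mu,x]|^2|x|^2\big)}{|x|^8}\le0 .
\end{equation}
The inequality is Cauchy--Schwarz applied to $|\mu|^2=([\mu,x],x)$. So the forward flow preserves each $V_\delta$.

\begin{lemma}\label{le:transport}
Suppose that $W-W^0$ is flat along $\Sigma$ and vanishes on $V_\delta$. Let $A$ be a matrix function which is smooth in the polar coordinates $(x/|x|,|x|,z)$ up to $|x|=0$. Then $Y\mapsto WY+AY$ is a bijection of the space of germs, at a point of $\Sigma$, of vector functions which are flat along $\Sigma$ and vanish on $V_\delta$.
\end{lemma}

\begin{proof}
Let $\Phi_t$ be the flow of $W$, and let $\dot T_t=T_t\,(A\circ\Phi_t)$, $T_0=1$. The equation $WY+AY=R$ says that $\frac d{dt}(T_t\,Y\circ\Phi_t)=T_t\,R\circ\Phi_t$. Put
$$
Y=-\int_0^\infty T_t\,R\circ\Phi_t\,dt .
$$
A trajectory which enters $V_\delta$ stays there, with $z$ constant and $|x|$ nonincreasing. Until it enters, (\ref{eq:ness}) gives $|x(t)|\le e^{-\delta^2t/2}|x(0)|$, and $z$ moves by $O(|x(0)|^2)$. So trajectories starting near the given point remain in a compact set in polar coordinates, on which $W$ and $A$ are smooth.

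By Gronwall's inequality, the derivatives of order $k$ of $\Phi_t$ and $T_t$ in these coordinates are $O(e^{c_kt})$. Each derivative of $R$ at $\Phi_t(x,z)$ is either zero or $O(|x|^ne^{-n\delta^2t/2})$ for every $n$. Hence the integral converges with all derivatives, is flat along $\Sigma$, and vanishes on $V_\delta$. The same bounds give $T_t\,Y\circ\Phi_t\to0$ for any $Y$ in our space, which proves uniqueness.
\end{proof}

\section{Equivalence of singular foliations}

In this section no Poisson structure is involved. Near a point of a leaf $S$, a singular foliation $\F$ is the product of the foliation of $\R^{\dim S}$ by one leaf and a \textit{transverse foliation} vanishing at the origin \cite{AS}. We say that $S$ has \textit{type} $\fl$ if the normal space can be identified with $\fl$ so that the linear parts of the transverse foliation form $\ad\fl$. We say that $\F$ is \textit{locally linear} along $S$ if the transverse foliation is isomorphic to the germ of $\F_\fl$.

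The linear parts form a bundle of Lie algebras over $S$ with fiber $\fs$. Let $\Fr S$ be a connected component of its frame bundle, which has structure group $\Aut\fs$.

\subsection{Holonomy}

Passing through product charts along a loop in $S$ gives a \textit{holonomy map}, an automorphism of the transverse foliation. The \textit{linear holonomy is finite} if the differentials of these maps lie in finitely many cosets of $\Int\fl$.

\begin{lemma}\label{le:glue}
Let $\F$ be locally linear along an embedded leaf $S$. Assume either that $\pi_1(S)$ is finite, or that the linear holonomy is finite and there is a complete system of first integrals near $S$.

{\rm(a)} There is a foliate field near $S$ which vanishes on $S$ and whose linear part is the identity on the normal bundle.

{\rm(b)} If $S$ lies in a smooth hypersurface, with defining function $\rho$, to which $\F$ is tangent, then there is a foliate field $Y$ near $S$ with $d\rho(Y)>0$ on $S$.
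\end{lemma}

\begin{proof}
Let $\mathcal N$ be the restriction to $S$ of the sheaf of foliate fields modulo $\F$. By Lemma~\ref{le:split}(a), a class in $\mathcal N$ is determined by its action on first integrals. In a linear product chart it therefore has a representative independent of the leaf variables. So $\mathcal N$ is locally constant. Its monodromy group is finite; in the second case this follows from Lemma~\ref{le:hol}.

Fields as in (a) and (b) exist in a linear chart. For (a) take the Euler field. For (b), the tangent space of the hypersurface gives an invariant hyperplane in $\fl$. This hyperplane contains $\fs$, so a constant field from $\fz$ is transverse to it.

In both cases, the classes having a representative of the required kind form a convex set, and these sets are preserved by parallel transport. Averaging over the monodromy gives a global section of $\mathcal N$ with such local representatives. They differ by sections of $\F$, so a partition of unity combines them into a foliate field.
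\end{proof}

\subsection{Sufficient criteria}

\begin{theorem}\label{th:local}
Let $S$ be an embedded leaf of type $\fl$ of a singular foliation $\F$. Assume one of the following:
\begin{itemize}
\item[\rm(A)] there is a complete system of first integrals near $S$;
\item[\rm(B)] the leaves near $S$ have codimension at least $r$, and $\pi_1(\Fr S)$ is finite.
\end{itemize}
Then $\F$ is locally linear along $S$.
\end{theorem}

\begin{proof}
By semicontinuity of the rank, the bound on the codimension also holds in case (A). We call it the \textit{rank condition}. We use induction on $\dim\fs$. If $\fs=0$, the rank condition says that the transverse foliation is zero.

Let $\fs\neq0$, and write $\F$ also for the transverse foliation on $(\fl,0)$. It has generators $\eta_a$, depending linearly on $a\in\fs$, with linear parts $\xi_a$, and further generators $\zeta_j$ with zero linear parts.

\textit{Step} I (the zero set). Let $a$ run over a basis of $\fs$. The operator $\sum(\ad a)^T\ad a$ is invertible on $\fs$. So the $\fs$-valued equation
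\begin{equation}\label{eq:Sigma}
\sum(\ad a)^T\eta_a(p)=0
\end{equation}
defines a submanifold $\Sigma$ tangent to $\fz$ at $0$. We claim that all generators vanish on $\Sigma$ near $0$.

Otherwise there are $p_k\in\Sigma$, $p_k\to0$, at which the collection of their values has norm $\varepsilon_k>0$. Pull the generators back by $v\mapsto p_k+\varepsilon_kv$. Along a subsequence they converge, with all derivatives, to affine fields $t_a+\xi_a$ and $t_j$, where the constant vectors $t_a,t_j$ are not all zero. The structure functions converge to constants. So the limits span a Lie algebra, and its orbits have codimension at least $r$.

By Levi's theorem and Whitehead's lemma, this algebra contains the fields $v\mapsto[a,v-v_0]$ for some $v_0\in\fs$. By the rank condition, any constant field in it lies in $[\fs,x]\subset x^\perp$ for all regular $x\in\fl$, and so is zero. Hence $t_j=0$ and $t_a=-[a,v_0]$. Now (\ref{eq:Sigma}) gives $v_0=0$, a contradiction.

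We may thus assume that $\Sigma=\{x=0\}$. We use the notation of Section~\ref{se:flat} with $\fm=\fs$, and $\Eu$, $m_t$ refer to the variable $x$.

\textit{Step} II (formal normal form; compare \cite{Ce}). The linear parts of $\F$ at $z\in\Sigma$ form a subalgebra $\fh_z\subset\mathfrak{gl}(\fl)$ whose orbits have codimension at least $r$. Suppose that $\dim\fh_z>\dim\fs$ for a sequence $z\to0$. A limit subspace would strictly contain $\ad\fs$ and be tangent to the regular orbits, contrary to (F2). So $\fh_z$ is a smooth family. By the rigidity of semisimple subalgebras, $\fh_z=g(z)(\ad\fs)g(z)^{-1}$ with $g$ smooth and $g(0)=1$. Use the chart $(x,z)\mapsto z+g(z)x$ and recombine the generators. We obtain
\begin{equation}\label{eq:formal}
\eta_a=\xi_a+O(|x|^k),\qquad\zeta_j=O(|x|^k)
\end{equation}
with $k=2$.

Suppose (\ref{eq:formal}) holds for some $k\ge2$, and let $\zeta\in\F$ be $O(|x|^k)$. The wedge product of $\zeta$ with any $\dim\fl-r$ of the $\eta_a$ vanishes. Its lowest term shows that the part $\zeta^{(k)}$ of degree $k$ in $x$ is tangent to the regular orbits. So $\zeta^{(k)}=\sum p^a\xi_a$, with $p^a$ of degree $k-1$ in $x$ and smooth in $z$. Subtracting $\sum p^a\eta_a$ thus raises the order of each $\zeta_j$.

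Apply the same remark to $\zeta=[\eta_a,\eta_b]+\eta_{[a,b]}$. It shows that $a\mapsto\eta_a^{(k)}$ is a $1$-cocycle of $\fs$ modulo $\F_\fl$. By Whitehead's lemma, $\eta_a^{(k)}=[\xi_a,w]+\sum p_a^b\xi_b$ with smooth dependence on $z$. The flow of $w$ and the subtraction of $\sum p_a^b\eta_b$ give (\ref{eq:formal}) for $k+1$. The domain of $z$ does not shrink in this process. By Borel's lemma we may assume that $\eta_a-\xi_a$ and $\zeta_j$ are flat along $\Sigma$.

\textit{Step} III (the induction). The generators lift to $\hat\fl$ and generate a singular foliation $\hat\F$, which satisfies the rank condition. Up to terms flat along $H$, the lifts are the generators of the adjoint action. By (\ref{eq:shift}), the leaf $O$ through $(u,0,0)\in Z$ is the orbit of $u$ and has type $\fl_u$. Its linear holonomy is finite, since the stabilizer of $u$ has finitely many components. The algebra $\fs'=[\fl_u,\fl_u]$ is smaller than $\fs$. We claim that \textit{$\hat\F$ is locally linear along $O$ and has a foliate field $Y$ near $O$ with $d\rho(Y)>0$ on $O$}.

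In case (A), the lowest homogeneous term of $dc_1\wedge\dots\wedge dc_r$ at $0$ pulls back to an analytic form which vanishes on no open set. This is the lowest term, for the dilations of $(\rho,z)$, of the pull-back. So $\beta^*c$ is complete along $O$. The claim follows from the induction hypothesis and Lemma~\ref{le:glue}(b).

In case (B) we return to the whole neighborhood of $S$. By Step~I, the points near $S$ whose leaves have dimension $\dim S$ form a submanifold. Blow it up in the same way, replacing a tubular neighborhood by the product of the normal sphere bundle with $\R$. Then $O$ lies in an embedded leaf $\hat S$ with the same transverse foliation.

The group $\pi_1(S)$ is finite. Over the universal cover of $S$, the linearized foliation is associated with a principal bundle $P$ with group $G=\Int\fl$. Since $P$ covers $\Fr S$, the group $\pi_1(P)$ is finite. The manifold $P/G_u$ is a finite cover of $\hat S$, and by Step~II the bundle of linear parts pulls back to $P\times_{G_u}\fs'$. Hence $P/G'$ is a finite cover of $\Fr\hat S$, where $G'=\ker(G_u\to\Aut\fs')$. The group $G'$ has finite index in a real algebraic group, so it has finitely many components. Therefore $\pi_1(\Fr\hat S)$ and $\pi_1(\hat S)$ are finite. Apply the induction hypothesis and Lemma~\ref{le:glue}(b) to $\hat S$, and take the $\hat\fl$-component of the resulting field in the product chart. This proves the claim.

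\textit{Step} IV (linearization on a cone). By Step~III, near each $Z_c$ there is a foliate field $Y_c$ with $d\rho(Y_c)>0$. Its flow extends first integrals from $H$ to a neighborhood. Extend in this way $\kappa\circ\chi$, where $\kappa\ge0$ is a bump function at $c$ with small support. The product of this extension with $Y_c$ is foliate, and extends by zero to a germ along $Z$. A finite sum of such products is a foliate field $Y$ near $Z$ which is transverse to $H$.

The flow of $Y$ gives coordinates $(w,\tau)\in H\times\R$ near $Z$ in which the leaves are products of orbits with points. Expand $\rho\partial_\rho\sim\sum\tau^kX_k$, where the $X_k$ do not depend on $\tau$. Let $f$ be one of the first integrals $\chi_i(w)$, $\tau$. The function $\eta_a(\rho\partial_\rho f)=[\eta_a,\rho\partial_\rho]f$ is flat along $H$. By induction on $k$, every $X_kf$ is therefore a first integral. Form a Borel sum
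$$
X=\sum\kappa(\lambda_k\tau)\,\tau^kX_k,
$$
where now $\kappa$ is a cutoff equal to $1$ near $0$ and $\lambda_k\to\infty$ rapidly. Then all $Xf$ are first integrals. So the fields in $[X,\hat\F]$ annihilate all $f$, and are tangent to the leaves on a dense set. By local linearity and Lemma~\ref{le:split}(a), $X$ is foliate. Moreover, $X-\rho\partial_\rho$ is flat along $H$.

Push $X$ down to a cone, cut off $X-\Eu$, and apply (F5). This flat change of coordinates keeps the conclusion of Step~II, and makes $\Eu$ foliate on some $V_{2\delta}$ near $0$. On this cone the fields $m_t^*\eta_a$ take values in $T\F$, hence so do their limits $\xi_a$. By the rank condition, $T\F=T\F_\fl$ at regular points. So $\F$ annihilates $\chi$ on the cone, and
\begin{equation}\label{eq:cone}
\F\subset\F_\fl,\qquad T\F=T\F_\fl\qquad\text{on }V_{2\delta}.
\end{equation}

\textit{Step} V (extension). Put $W=\kappa W^0+(1-\kappa)\eta_s$, where $\kappa$ is a function of $x/|x|$ supported in $V_{2\delta}$ and equal to $1$ on $V_\delta$. By (\ref{eq:cone}), $W$ lies in $\F_\fl$ on $V_{2\delta}$, and it lies in $\F$ off the support of $\kappa$. So its flow preserves $T\F$.

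Both $W-W^0$ and $[W,\Eu]$ are flat along $\Sigma$ and vanish on $V_\delta$. By Lemma~\ref{le:transport}, with $A=-DW$, there is a field $Y$ with the same two properties such that $[W,\Eu+Y]=0$. Apply (F5) to $\Eu+Y$. This changes nothing on $V_\delta$. In the new coordinates $W$ commutes with $\Eu$ and differs from $W^0$ by a flat term, so $W=W^0$.

The flow of $W^0$ now preserves both $T\F$ and $\chi$. By (\ref{eq:ness}), a trajectory which never enters $V_\delta$ tends to $\Sigma$, so it lies in the nowhere dense set $\{\nu=0\}$. Hence (\ref{eq:cone}) implies that $\F$ annihilates $\chi$ near $0$, and $\F\subset\F_\fl$. The linear parts agree, so (\ref{eq:IF}) and Nakayama's lemma give $\F=\F_\fl$.
\end{proof}

\begin{corollary}\label{co:semilocal}
Let $E=P\times_G\fl$ with $G$ admissible. Let $\F$ be a singular foliation near $B$ which has $B$ as a leaf and $\F_E$ as its linearization. Under {\rm(A)} or {\rm(B)}, there is a diffeomorphism $\phi=\id+O_2$ with $\phi^*\F=\F_E$ near $B$.
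\end{corollary}

\begin{proof}
By Theorem~\ref{th:local}, there is a field $X$ as in Lemma~\ref{le:glue}(a). The first jet of $X-\Eu$ along $B$ is a bundle map $E\to TB$. It is also the first jet of a section of $I\F$, which we subtract. Then $X=\Eu+O_2$, and by (F5) we may assume that $\Eu$ is foliate. The argument leading to (\ref{eq:cone}) gives $\F\subset\F_E$. Equality follows from (\ref{eq:IF}) and Nakayama's lemma.
\end{proof}

\section{Cohomological obstructions}

\subsection{Formal exactness}

For the induction we now let $G$ act on $\fl$ with a kernel. We assume that its image in $\Aut\fl$ is admissible, and that its Lie algebra is a subalgebra of $\fl$ which contains $\fs$ and acts by $\ad$.

A \textit{cochain} on an open subset of $E=P\times_G\fl$ is a $G$-invariant smooth family of differential forms on $P$, parametrized by $\fl$ and defined over that subset. The differential $d$ is taken along $P$, and it commutes with multiplication by first integrals. This is the complex of the action Lie algebroid of $TP/G$ on $E$.

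For semisimple $u$, the pair $(G_u,\fl_u)$ satisfies the same assumptions. The map $[p,y]\mapsto[p,u+y]$ identifies a neighborhood of the zero section in $P\times_{G_u}\fl_u$ with a neighborhood of the \textit{closed leaf} $S_u=P/G_u$. It also identifies the cochains.

\begin{definition}
A cocycle $w$ on $U\subset E$ is \textit{formally exact} if, for every semisimple $u$, every compact $Q\subset S_u\cap U$ and every $n$, there is a cochain $b$ near $Q$ such that $w-db$ vanishes to order $n$ along $S_u$.
\end{definition}

\begin{theorem}\label{th:exact}
A formally exact cocycle of positive degree on a neighborhood of $B$ is exact on a smaller neighborhood of $B$.
\end{theorem}

\begin{proof}
Primitives on a finite regular cover can be averaged, so we may assume that $G$ acts through $\Int\fl$. Reduce $P$ to the stabilizer of the Cartan decomposition. Then all objects of Section~\ref{se:flat} are defined fiberwise. By the \textit{weak form} of the theorem we mean exactness near each compact subset of $B$.

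We start with a remark.
\begin{itemize}
\item[$(*)$] \textit{A cocycle $w$ which is flat along $\Sigma$ and vanishes on $V_\delta$ has a flat primitive near $B$.}
\end{itemize}
Indeed, $s$ is a section of the algebroid with anchor $W^0$. In a trivialization, $L_s=d\,\mathbf i_s+\mathbf i_sd$ has the form $W^0+A$ with $A$ homogeneous of degree zero. By Lemma~\ref{le:transport}, the equation $L_sb=\mathbf i_sw$ has unique local solutions which are flat and vanish on $V_\delta$. They fit together. Since $L_s(db-w)=0$, uniqueness gives $db=w$.

\textit{Step} I. Suppose the weak form is known for $\fl_u$ for all semisimple $u\in\fm\setminus\{0\}$. We show that a formally exact $w$ which is flat along $\Sigma$ has a flat primitive near each compact $Q\subset B$.

The pull-back of $w$ to $P\times_G\hat\fl$ is formally exact: off $H$ by assumption, and on $H$ by flatness. By (\ref{eq:shift}) and the weak form, it has a primitive near the part of each $Z_c$ over $Q$. A partition of unity by functions of $\chi(u)$ gives a primitive $b$ near the part of $Z$ over $Q$. The Taylor coefficients of $b$ in $\rho$ are cocycles. Their Borel sum, formed with cutoffs in $\rho$, is again a cocycle. Subtracting it, we make $b$ flat along $H$. Push $b$ down, cut it off, and apply $(*)$ to $w-db$.

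\textit{Step} II. We prove the weak form by induction on $\dim\fs$, taking $\fm=\fs$. Choose a relatively compact open set $B'\supset Q$ with a finite good cover, and a small ball $D\subset\fz$. The Taylor coefficient $w_k(z)$ of degree $k$ in $x$ is a smooth family of cocycles in the Fr\'echet complex
$$
\big(\Omega^\bullet(P|_{B'})\otimes S^k\fs^*\big)^G .
$$
Each $w_k(z)$, $z\in D$, is exact, by the hypothesis for the leaf $B\times\{z\}$.

Over a contractible base this complex computes Lie algebra cohomology. By Mayer--Vietoris its cohomology is finite-dimensional, so $d$ has closed range. Smooth maps lift through surjections of Fr\'echet spaces \cite[Ch.~43--44]{Tr}. We can therefore choose primitives of $w_k(z)$ smooth in $z$. By Borel's lemma, $w$ is cohomologous to a cocycle flat along $B'\times D$. If $\fs=0$, this cocycle is zero. Otherwise Step~I applies, by the induction hypothesis.

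\textit{Step} III. Now take $\fm=\fl$, so that $\Sigma=B$. Each Taylor coefficient of $w$ along $B$ is exact on every $B'$ as above. The cohomology groups over these sets are finite-dimensional, so by the Mittag-Leffler argument it is exact on $B$. By Borel's lemma we may assume that $w$ is flat along $B$.

Exhaust $B$ by compact sets $Q_n$, each contained in the interior of the next. Steps~I and~II give flat primitives $b_n$ near $Q_n$. Fix a cone $V_\delta$ on which $\nu$ is comparable with $|x|$. On this cone, over $Q_n$, put
$$
b=b_n+\sum_{j\ge n}\kappa(\lambda_j\nu)\,(b_{j+1}-b_j),
$$
where $\kappa$ is a cutoff equal to $1$ near $0$. Choose $\lambda_j$ so large that the $j$th term is defined over $Q_j$ and its derivatives of order at most $j$ are bounded by $2^{-j}|x|^j$. Then $b$ is flat, and $db=w$ because $\nu$ is invariant. The germ of $b$ along $B$ does not depend on $n$. Cut $b$ off and apply $(*)$ to $w-db$.
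\end{proof}

\subsection{Periods}

A \textit{leafwise form} is an alternating $C^\infty$-multilinear form on $\F_E$. Equivalently, it is a cochain which, at each regular $x$, is annihilated by contraction with the Lie algebra of $G_x$. It restricts to an ordinary form on each regular leaf and is determined by these restrictions. The \textit{periods} of a closed leafwise $2$-form are its integrals over $2$-cycles in regular leaves.

\begin{lemma}\label{le:primitive}
Let $G$ be admissible and let $\theta$ be a connection form on $P$. If $b$ is a $1$-cochain near $B$ and $db$ is leafwise, then $b=\alpha+\langle v,\theta\rangle$, where $\alpha$ is leafwise and $v$ is equivariant with values in $\fs$. If $b=O_2$, then $\alpha,v=O_2$.
\end{lemma}

\begin{proof}
Define an $\fs$-valued vertical field $w$ by $\langle w,a\rangle=b(a)$ for $a\in\fs$. If $x$ is regular and $a\in\fs\cap\fl_x$, then the form $b_x$ is invariant under $a$. Hence $d\,\mathbf i_ab_x=-\mathbf i_a\,db_x=0$. Thus all $w\chi_i=\langle w,\nabla\chi_i\rangle$ are first integrals. Take $v=w^e$. Since $w-v$ is orthogonal to $\fl_x$, the cochain $b-\langle v,\theta\rangle$ is leafwise. The last assertion follows as in Lemma~\ref{le:factor}.
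\end{proof}

\begin{lemma}\label{le:taylor}
Let $G$ act through $\Int\fl$. Each Taylor coefficient $C_k$ along $B$ of a closed leafwise $2$-form can be written as
\begin{equation}\label{eq:Ck}
C_k=db+\sum f_j\,\pi^*\gamma_j,
\end{equation}
where $b$ is homogeneous of degree $k$, the $f_j$ form a basis of the invariant polynomials of degree $k$, and the $\gamma_j$ are closed $2$-forms on $B$.
\end{lemma}

\begin{proof}
Dividing $P$ by the kernel of the action, we may assume $G=\Int\fl$. Let $\varrho$ be the representation on $S^k\fl^*$, and let $e_i,e^i$ be bases of $\fs$ dual under the Killing form. For $h=\sum\varrho(e_i)\,\mathbf i_{e^i}$ we have $dh+hd=-\sum\varrho(e_i)\varrho(e^i)$ on invariant forms. This operator is invertible on the nontrivial isotypic components, so these components of $C_k$ are exact.

What remains is $\sum f_j\eta_j$ with closed invariant forms $\eta_j\in\Omega^2(P)$. Since $G$ is semisimple, $\eta_j$ has an equivariant moment map $m_j$, with $\mathbf i_a\eta_j=-d\langle m_j,a\rangle$. Then $\eta_j-d\langle m_j,\theta\rangle$ is basic.
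\end{proof}

\begin{proposition}\label{pr:periods}
A closed leafwise $2$-form $C$ with zero periods is formally exact.
\end{proposition}

\begin{proof}
Passing to the slice at a closed leaf, it suffices to show that the Taylor coefficients $C_k$ along $B$ are exact. As before, we may assume that $B$ is connected and $G=\Int\fl$. Dilating a cycle towards $B$ and expanding its period, we see that $C_k$ has zero periods. In (\ref{eq:Ck}) write $b=\alpha+\langle v,\theta\rangle$ by Lemma~\ref{le:primitive}. Here $v$ is homogeneous, hence polynomial.

Let $\fh$ be a Cartan subalgebra of $\fl$ containing a maximal abelian subalgebra of $\mathfrak k$, and let $L=\exp\ad\fh$. For regular $x\in\fh$, the manifold $P/L$ covers the leaf through $x$. Therefore
$$
\sum f_j(x)\,[\gamma_j]+[\,d\langle v(x),\theta\rangle\,]=0\quad\text{in }H^2(P/L).
$$
The last class depends linearly on $v(x)\in\fh$. The identity is polynomial in $x$, so it extends to $\fh_{\mathbb C}$. Average it over the Weyl group. The first term is unchanged. The second disappears, because $v$ is equivariant and takes values in $\fs$.

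So every $\gamma_j$ becomes exact on $P/L$, and hence on the subbundle with fiber $K/T$, where $K\subset G$ is maximal compact and $T$ is its maximal torus. The real cohomology of the base injects into that of such a flag bundle. Thus the $\gamma_j$ are exact, and so is $C_k$.
\end{proof}

\section{Linearizability and normal forms}

\subsection{Deformed linearized structures}

We return to the leaf $(B,\omega)$ of $(M,\Psi)$, assume (H), and fix an exponential map. Recall from \cite[Section~4.1]{Vo2} that $\Pi=\Pi^{(1)}+O_2$. The tensor $\Pi^{(1)}$ couples the fiberwise Lie--Poisson structure with a form $\omega-\langle x,\mathcal R\rangle$ by means of a linear connection whose curvature is inner.

Let $G$ be generated by $\Int\fg$ and the holonomy of this connection. Condition (H) says that $G$ is admissible. Identifying $\fg^*$ with $\fg$ by a $G$-invariant form, we have $E=P\times_G\fg$, where $P$ is connected and has a connection form $\theta$. The curvature of $\theta$ is the $[\fg,\fg]$-component of $\mathcal R$. Near $B$ the symplectic foliation of $\Pi^{(1)}$ is $\F_E$.

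\begin{remark}\label{re:group}
The linearized structures given by two exponential maps are isomorphic under the flow of a field in $I\F_E$, hence under an element of $\fD$ \cite[Corollary~4.5 and the proof of Theorem~3.4]{Vo2}. Suppose that $\phi^*\Pi=\Pi^{(1)}$, where $\phi$ fixes $B$ and has normal derivative $\ell$. Then $\mathbf f\phi\ell^{-1}$ is an exponential map for which $\Psi$ equals its own linearization. So a linearizing map can always be taken in $\fD$, and our notion of linearizability agrees with that of \cite{Vo2}.
\end{remark}

A Poisson tensor $\Pi'$ with foliation $\F_E$ defines a closed leafwise form $\omega_{\Pi'}$ by $\omega_{\Pi'}(\xi,\Pi'^\sharp\beta)=\beta(\xi)$. This is the symplectic form of its leaves. Write $\omega^{(1)}$ for the form of $\Pi^{(1)}$. For equivariant $v=O_2$ put
$$
\sigma_v=(\id+v)^*\omega^{(1)}-\omega^{(1)}.
$$
The map $\id+v$ preserves the fields $\xi_a$ and the horizontal lifts. Hence $\sigma_v$ has no mixed component, and
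$$
\sigma_v(\xi_a,\xi_b)=\langle v,[a,b]\rangle,\qquad
\sigma_v(\hor u_1,\hor u_2)=-\langle v,\mathcal R(u_1,u_2)\rangle .
$$
In particular, $\sigma_v$ is \textit{linear} in $v$. By the structure equation,
\begin{equation}\label{eq:sigma}
\sigma_v=-d\langle v,\theta\rangle\qquad\text{if $v$ takes values in $[\fg,\fg]$}.
\end{equation}
Let $\mathcal Z$ be the space of germs at $B$ of closed leafwise $2$-forms with values in $I^2$. Define
\begin{equation}\label{eq:H}
\mathcal H=\mathcal Z\big/\big(\mathcal Z\cap\{d\alpha+\sigma_v:\ \alpha\in I\Omega^1(E),\ v=O_2\text{ equivariant}\}\big).
\end{equation}

\begin{proposition}\label{pr:deform}
{\rm(a)} The map $\Pi'\mapsto\omega_{\Pi'}-\omega^{(1)}$ is a bijection from the germs of Poisson tensors $\Pi'=\Pi^{(1)}+O_2$ with foliation $\F_E$ onto $\mathcal Z$. Denote its inverse by $C\mapsto\Pi^{(1)}_C$.

{\rm(b)} The tensors $\Pi^{(1)}_C$ and $\Pi^{(1)}_{C'}$ are isomorphic by an element of $\fD$ if and only if
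\begin{equation}\label{eq:equiv}
C=(\id+v)^*C'+\sigma_v+d\alpha
\end{equation}
for some $\alpha\in I\Omega^1(E)$ and some equivariant $v=O_2$.
\end{proposition}

\begin{proof}
(a) Write $\sharp$ for the bundle map of $\Pi^{(1)}$. Let $c=O_2$ be a bivector field annihilating the $d\chi_i$. By Lemma~\ref{le:split}(a), (\ref{eq:IF}) and a partition of unity, $c^\sharp=\sharp\circ A$ for an endomorphism $A$ of $T^*E$ which vanishes on $B$.

For $C\in\mathcal Z$ apply this to $c(\alpha,\beta)=C(\sharp\alpha,\sharp\beta)$. We get
$$
(\omega^{(1)}+C)(\xi,\sharp\beta)=((1+A)\beta)(\xi).
$$
So $\sharp\circ(1+A)^{-1}$ is a smooth tensor inverse to $\omega^{(1)}+C$ along the leaves. It is skew and Poisson on the regular set, hence everywhere. It differs from $\sharp$ by $-c^\sharp(1+A)^{-1}=O_2$.

Conversely, given $\Pi'$, apply the same remark to $c=\Pi'-\Pi^{(1)}$. Then the bivector field $(\omega_{\Pi'}-\omega^{(1)})(\sharp\,\cdot,\sharp\,\cdot)$ has bundle map $-c^\sharp(1+A)^{-1}=O_2$.

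(b) The map $\psi=\id+v$ pulls $\Pi^{(1)}_{C'}$ back to $\Pi^{(1)}_{C''}$, where $C''=\psi^*C'+\sigma_v$. Assume (\ref{eq:equiv}), and let $\Pi_t$ correspond to $C''+t\,d\alpha\in\mathcal Z$. The field $u_t=\Pi_t^\sharp\alpha$ lies in $I\F_E$ and satisfies $\mathbf i_{u_t}\omega_{\Pi_t}=-\alpha$. So its flow lies in $\fD$ and carries $\Pi_0$ to $\Pi_1=\Pi^{(1)}_C$.

Conversely, let $\phi^*\Pi^{(1)}_{C'}=\Pi^{(1)}_C$, and write $\phi=\psi\circ\tau_1$ by Lemma~\ref{le:factor}. The generator of the isotopy $\tau_t$ is $(\Pi^{(1)}_{C''})^\sharp\alpha_t$ with $\alpha_t\in I\Omega^1(E)$. Cartan's formula gives $C-C''=-d\int_0^1\tau_t^*\alpha_t\,dt$.
\end{proof}

\begin{proposition}\label{pr:test}
Let $C\in\mathcal Z$. Then $[C]=0$ in $\mathcal H$ if and only if $C-\sigma_v$ has zero periods near $B$ for some equivariant $v=O_2$. If $\fg$ is semisimple, this holds if and only if $C$ is formally exact near $B$.
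\end{proposition}

\begin{proof}
The necessity follows from Stokes' theorem and from (\ref{eq:sigma}). For the sufficiency, by Proposition~\ref{pr:periods} and Theorem~\ref{th:exact} we may assume that $C=db$. The Taylor terms of $b$ of degree at most one are closed, so we can remove them. Lemma~\ref{le:primitive} and (\ref{eq:sigma}) give $C=d\alpha-\sigma_v$, with $v=O_2$ and a leafwise form $\alpha=O_2$.

The vector field $\beta\mapsto\alpha(\sharp\beta)$ is $O_2$ and annihilates $\chi$. By Lemma~\ref{le:split}(a) and (\ref{eq:IF}) it equals $-\sharp\tilde\alpha$ with $\tilde\alpha\in I\Omega^1(E)$. Then $\tilde\alpha$ restricts to $\alpha$, so $[C]=0$.
\end{proof}

\subsection{Main results}

Throughout, $B$ is an embedded symplectic leaf satisfying (H).

\begin{theorem}\label{th:normal}
The following are equivalent:
\begin{itemize}
\item[\rm(a)] $\Psi$ has a complete system of Casimir functions near $B$;
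\item[\rm(b)] $\phi^*\Pi=\Pi^{(1)}_C$ for some $C\in\mathcal Z$ and some diffeomorphism $\phi=\id+O_2$.
\end{itemize}
If $\pi_1(P)$ is finite, they are also equivalent to
\begin{itemize}
\item[\rm(c)] $\rank\Psi\le\dim M-r$ near $B$.
\end{itemize}
Up to $\fD$, these germs are classified by $C$ modulo the relation {\rm(\ref{eq:equiv})}.
\end{theorem}

\begin{proof}
Since $G$ is admissible, there are $r$ algebraically independent $G$-invariant polynomials. They form a complete system for $\Pi^{(1)}_C$. So (b) implies (a), and (a) implies (c).

The symplectic foliation of $\Pi$ has linearization $\F_E$. Under (a) it satisfies (A). Under (c) with $\pi_1(P)$ finite it satisfies (B), since $P$ is a finite cover of $\Fr B$. By Corollary~\ref{co:semilocal}, $\phi^*\Pi$ has foliation $\F_E$, where $\phi$ is the flow of a time-dependent field of order $O_2$. Since $\Pi^\sharp df$ vanishes on $B$ for $f\in I$, such a flow does not change the first jet of $\Pi$. Now apply Proposition~\ref{pr:deform}.
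\end{proof}

The group $\pi_1(P)$ is finite, for instance, if $\pi_1(B)$ is finite and $\fg$ has no noncompact simple factor of Hermitian type.

\begin{theorem}\label{th:main}
The following are equivalent:
\begin{itemize}
\item[\rm(i)] $\Psi$ is linearizable at $B$;
\item[\rm(ii)] $\Psi$ has a complete system of Casimir functions, and $[C]=0$ in $\mathcal H$ for one, and then for every, normal form $\Pi^{(1)}_C$;
\item[\rm(iii)] for some exponential map, $\Pi$ and $\Pi^{(1)}$ have the same leaves in a neighborhood of $B$, and every $2$-cycle in such a leaf has the same symplectic area for both.
\end{itemize}
\end{theorem}

\begin{proof}
A linearizable structure has a complete system. Hence the equivalence of (i) and (ii) follows from Theorem~\ref{th:normal}, Remark~\ref{re:group}, and Proposition~\ref{pr:deform}(b) with $C'=0$. By Remark~\ref{re:group}, (i) implies that $\Pi=\Pi^{(1)}$ for some exponential map, which gives (iii).

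Assume (iii). The Hamiltonian fields of $\Pi$ annihilate $\chi$. By Lemma~\ref{le:split}(a), (\ref{eq:IF}) and Nakayama's lemma, the foliation of $\Pi$ is $\F_E$. So $\Pi=\Pi^{(1)}_C$, where $C$ has zero periods. By Proposition~\ref{pr:test}, $[C]=0$, and (i) follows.
\end{proof}

\begin{remark}
Let $\fg$ be semisimple of compact type. Then \cite[Theorem~4.12]{Vo2}, which rests on Conn's theorem, shows that a complete system always exists. We do not reprove this. The Casimir cocycle of \cite{Vo2}, pulled back to $E$, is an element of $\mathcal Z$, and the two meanings of $\Pi^{(1)}_C$ agree. In this case Theorem~\ref{th:main} is the criterion of \cite[Theorem~4.14]{Vo2}.
\end{remark}

For a series of split algebras, the jump of rank found by Weinstein \cite{We2} turns out to be the only obstruction.

\begin{corollary}
Let $n\ge3$ be odd, and let $\Psi$ vanish at a point with isotropy Lie algebra $\mathfrak{sl}_n(\R)$. Then $\Psi$ is smoothly linearizable there if and only if $\rank\Psi\le n^2-n$ nearby.
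\end{corollary}

\begin{proof}
Here $P=G=SL_n(\R)$ has finite fundamental group. By Theorems~\ref{th:normal} and~\ref{th:main} and Proposition~\ref{pr:test}, it suffices to show that every $C\in\mathcal Z$ is formally exact. For semisimple $u$,
$$
G_u=S\Big(\prod GL_{k_i}(\R)\times\prod GL_{l_j}(\mathbb C)\Big).
$$
Apply Lemma~\ref{le:taylor} on $G/G_u^0$ and average over $G_u/G_u^0$. Each Taylor coefficient of $C$ along $S_u$ becomes cohomologous to a $G_u$-invariant sum $\gamma=\sum f_p\pi^*\gamma_p$, with closed forms $\gamma_p$ on $G/G_u^0$.

Since $H^1(G)=H^2(G)=0$, the space $H^2(G/G_u^0)$ has a basis consisting of the first Chern classes of the complex blocks and the Euler classes $e_i$ of the real blocks with $k_i=2$. The Chern classes are represented by forms $d\langle\lambda,g^{-1}dg\rangle$ with $\lambda$ central in $\fg_u$, and these are exact cochains.

Since $n$ is odd, some real block has odd size. For $k_i=2$, consider the element of $G_u$ which is a reflection on the $i$th block, is $-1$ on that odd block, and is the identity elsewhere. It fixes the invariant polynomials of $\fg_u$, changes the sign of $e_i$, and fixes the other basis classes. So $e_i$ does not occur in $\gamma$. Thus $\gamma$ is exact on the finite cover, and hence on $S_u$.
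\end{proof}

We end with examples which show the limits of these results.

\begin{example}
Let $B$ be a point and $\fg=\mathfrak{sl}_2(\R)$. The regular leaves are noncompact surfaces, so all periods vanish and $\mathcal H=0$. Hence $\Psi$ is linearizable exactly when it has a Casimir function whose differential is not flat. Weinstein's nonlinearizable structure \cite{We1} therefore has no such function, although it satisfies the rank bound. So the Casimir condition cannot be omitted from Theorem~\ref{th:main}, and (c) does not imply (a) in Theorem~\ref{th:normal} in general.
\end{example}

\begin{example}\label{ex:sl2}
Let $B$ be a closed symplectic surface, $\fg=\mathfrak{sl}_2(\R)$ and $\chi=\det$. Let $P$ be the $PSL_2(\R)$-bundle induced by a circle bundle with nonzero Euler number. For a smooth function $f$ with $f(0)=0$ put
$$
C=f(\chi)\,\pi^*\omega .
$$
This is a Casimir cocycle in the sense of \cite{Vo2}, and its class in the cohomology used there is nonzero whenever the germ of $f$ is nonzero. Nevertheless, \textit{$\Pi^{(1)}_C$ is linearizable if and only if $f$ is flat at $0$}.

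Indeed, the equivariant fields are $v=g(x)\,x$ with $g$ a first integral. A hyperbolic leaf is homotopy equivalent to $P$, where both $C$ and $\sigma_v$ are exact. Let $j\in\mathfrak k$ have determinant $1$. The elliptic leaf through $tj$ retracts onto a copy of $B$. The periods of $C$ and $\sigma_v$ on this copy are $af(t^2)$ and $e\,t\,g(tj)$, where $a=\int_B\omega$ and $e\neq0$ is proportional to the Euler number. By Proposition~\ref{pr:test}, $[C]=0$ if and only if
\begin{equation}\label{eq:ex}
af(t^2)=e\,t\,g(tj)
\end{equation}
for a first integral $g$ with $g(0)=0$. The Taylor series of $g(tj)$ is even, so (\ref{eq:ex}) forces $f$ to be flat. If $f$ is flat, then (\ref{eq:ex}) defines $g$ on the elliptic orbits, and $g$ extends smoothly by zero.

For $f(\chi)=\chi^{k+1}$, $k\ge1$, the same formula gives $g$ of class $C^k$. Then $\id+v$ is a $C^k$ diffeomorphism which matches the leaves and the symplectic areas of $\Pi^{(1)}_C$ and $\Pi^{(1)}$, although $\Pi^{(1)}_C$ is not linearizable. So no finite smoothness of the exponential map suffices in (iii).
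\end{example}

\begin{example}
Theorem~\ref{th:normal} does not extend to arbitrary Lie algebras. The tensor $(z+x^2+y^2)\,\partial_x\wedge\partial_y$ on $\R^3$ has the Heisenberg algebra as its linear part, and $z$ is a Casimir function without critical points. Its two-dimensional leaves with $z<0$ are not closed, while all leaves of the linear part are closed. So its foliation is not linearizable.
\end{example}

\end{document}
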